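\documentclass[a4paper,leqno,12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{a4wide}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newcounter{NNN}[section]
\renewcommand{\theNNN}{\thesection.\arabic{NNN}}
\newcommand{\nn}{\par\vskip 3mm\refstepcounter{NNN}\noindent{\bf \theNNN. }}
\newcommand{\hd}[1]{\par\vskip 3mm\noindent{\bf #1}\ }
\newcommand{\eop}{\hfill$\Box$\par\vskip 2mm}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Y}{\mathbf Y}
\newcommand{\tO}{\widetilde O}
\newcommand{\SL}{{\rm SL}}

\begin{document}
\thispagestyle{empty}

\noindent{\bf\Large On the real zeros of the Epstein zeta function\\[2mm] of a random lattice}\\[.5cm]
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
In 2006 Sarnak and Str\"ombergsson drew attention to the lattices whose Epstein zeta function does not vanish on the positive real axis. S\"odergren later proved that the Haar measure of this set of lattices tends to zero as the dimension $n$ grows.

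Here we determine the rate of decay: the measure is $n^{-3/8+o(1)}$. With the same precision we find the probability that all positive real zeros lie in a prescribed interval around the central point. The main step is a joint Gaussian approximation for sums over exponentially many vectors of a lattice and of its dual. Its error is $n^{-1+o(1)}$, which is small enough to treat rare events, and it needs Rogers' formula for four vectors only.
\end{abstract}

\tableofcontents

\section{Introduction}

We consider the space $X_n$ of lattices of covolume one in $\R^n$ with its $\SL_n(\R)$-invariant probability measure $\mu$. The Epstein zeta function
\[
E(L,s)=\sum_{v\in L\setminus 0}|v|^{-2s},\qquad {\rm Re}\,s>n/2,
\]
continues meromorphically to the plane, with a single pole at $s=n/2$. The completed function $\pi^{-s}\Gamma(s)E(L,s)$ is invariant under $(L,s)\mapsto(L^*,n/2-s)$, where $L^*$ is the dual lattice. One has $E(L,0)=-1$, and $E(L,s)\to-\infty$ as $s$ increases to $n/2$. We ask how often $E(L,s)$ stays negative in between, and prove the following result.

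\hd{Main Theorem.}\emph{As $n\to\infty$ we have
\[
\mu\{L\in X_n:\ E(L,s)\ne0\ \text{for all real}\ s>0\}=n^{-3/8+o(1)}.
\]
More generally, uniformly for $\alpha,\alpha^*\in[0,n/4]$, the probability that $E(L,s)$ has no zero in $(0,\frac n4-\alpha^*]\cup[\frac n4+\alpha,\frac n2)$ equals
\begin{equation}\label{main}
\Big(\frac{1+\alpha}{n}\cdot\frac{1+\alpha^*}{n}\Big)^{3/16}\,n^{o(1)}.
\end{equation}}

For instance, $\alpha^*=n/4$ gives the tail of the largest real zero: for fixed $0\le\vartheta<1$ it lies below $n/4+n^\vartheta$ with probability $n^{-3(1-\vartheta)/16+o(1)}$.

\nn{\bf Remark.} Sarnak and Str\"ombergsson \cite{SaS} observed that a lattice which minimizes $E(\cdot,s)$ for all $s\in(0,n/2)$ has no positive real zero, and asked whether lattices without such zeros exist in high dimensions. S\"odergren \cite{So} studied this question for a random lattice. For fixed $0<\varepsilon<1/4$ he proved that the probability of no zero in $[(\frac14+\varepsilon)n,\frac n2)$ has a positive limit, and that this limit tends to $0$ with $\varepsilon$. So the first probability in the Main Theorem is $o(1)$. His argument gives no rate and no lower bound, and he left the behaviour near $s=n/4$ as an open problem.

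Near that point exponentially many vectors of both $L$ and $L^*$ contribute. Str\"ombergsson and S\"odergren proved a central limit theorem for balls of subexponential volume \cite{SS1}, and showed that the lengths of the first vectors of $L$ and $L^*$ give independent Poisson processes in the limit \cite{SS2}. Quantitative Poisson approximations are due to Kim \cite{Ki} and Klartag \cite{Kl}. Our problem requires the exponential range, both lattices at once, and an error well below $n^{-3/8}$.
\vskip 3mm

The exponent comes from the theory of random polynomials. Dembo, Poonen, Shao and Zeitouni \cite{DPSZ} expressed the probability that a Kac polynomial has no real zero through the persistence exponent of a stationary Gaussian process. Its value was found by Poplavskyi and Schehr \cite{PS} and by FitzGerald, Tribe and Zaboronski \cite{FTZ}. The last paper proves that a power series with independent standard Gaussian coefficients has no zero in $[-1+2\varepsilon,1-2\varepsilon]$ with probability asymptotic to $C\varepsilon^{3/8}$. After the substitution $x=\tanh(t/2)$ this gives

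\hd{Proposition} (\cite{FTZ}){\bf.} \emph{The centred stationary Gaussian process with correlation $1/\cosh(t/2)$ is negative on an interval of length $T\ge0$ with probability $\asymp e^{-3T/16}$.}
\vskip 3mm

Our task is therefore to compare the lattice with this process. We need some notation. Throughout, $n$ is large, $\ell=\log n$, and $c,C>0$ denote absolute constants which may change from line to line. We write $\tO(x)$ for $O(\ell^Cx)$ and $\E$ for the integral against $\mu$. For a function $H$ on $X_n$ we put $H^*(L)=H(L^*)$; the map $L\mapsto L^*$ preserves $\mu$. With $\omega_n$ the volume of the unit ball, set
\[
u(x)=\log\big(\tfrac12\omega_n|x|^n\big),\qquad
S_h(L)=\frac12\sum_{v\in L\setminus0}h(u(v)),\qquad W_h=S_h-\int_\R h\,e^udu
\]
for a real function $h$ on $\R$, and
\[
\langle h,g\rangle=\int_\R hg\,e^udu,\qquad \|h\|=\langle h,h\rangle^{1/2},\qquad [h]=\|h\|+\sup|h|.
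\]

\nn\label{defw}{\bf Definition.} A \emph{weight} is a function $\rho=F(\Y)e^{-S}$ on $X_n$ of the following kind.
\begin{itemize}
\item[i)] $\Y=(Y,Y^*)$ with $Y=(W_{h_1},\dots,W_{h_m})$ and $m\le\ell^{10}$. The $h_i$ are smooth, are supported in $[2\ell-1,n/20]$, and satisfy $\|h_i\|,\|h_i'\|\le\ell^{10}$ and $|h_i|,|h_i'|\le\ell^{10}/n$.
\item[ii)] $F:\R^{2m}\to[0,1]$ is smooth, and its first and second partial derivatives are bounded by $\ell^{10}$.
\item[iii)] $S=S_f+S_f^*$, where $f$ is smooth and supported in $[-1,\log\ell]$, with $0\le f\le1$ and $|f'|\le2$. We allow $f=0$.
\end{itemize}
We denote by $\gamma$ the law on $\R^{2m}$ of two independent centred Gaussian vectors, each with covariance matrix $(\langle h_i,h_k\rangle)$. We put $\langle h\rangle_f=\int he^{u-f}du$.
\vskip 3mm

The factor $e^{-S}$ favours lattices with few short vectors. Our first result says that $\Y$ is Gaussian and independent of this factor, up to a small error.

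\hd{Theorem A.}\emph{For every weight we have
\[
\E\rho=\E e^{-S}\int F\,d\gamma+\tO(1/n).
\]}

The parts of the zeta function which are not seen by $\Y$ have to be bounded on an event of polynomially small probability. This is done by our second result.

\hd{Theorem B.}\emph{Let $\rho$ be a weight. Let $h$ be smooth with compact support in $(-\infty,0.18n]$, orthogonal to $h_1,\dots,h_m$, and with $[h],[h']\le\ell^{10}$. Then
\begin{align*}
\E\big[\rho\,(S_h-\langle h\rangle_f)\big]&=\tO(1/n),\\
\E\big[\rho\,(S_h-\langle h\rangle_f)^2\big]&=\langle h^2\rangle_f\,\E\rho+\tO(1/n).
\end{align*}
The same holds with $S_h^*$ in place of $S_h$.}
\vskip 3mm

Both theorems are proved by integration by parts on $X_n$. The underlying principle is a form of Stein's method: an eigenfunction of the Laplacian is nearly Gaussian if its gradient has nearly constant length (Meckes \cite{Me}; see \cite{NP} for the interpolation that we use). The required concentration of gradients is Theorem \ref{key}. It is a fourth moment estimate, and we obtain it by unfolding. In the last part of the proof we follow the plan of \cite{DPSZ}, in that we separate a central range, which produces the exponent, from end ranges, which cost only $n^{o(1)}$.

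\section{Siegel transforms and their derivatives}

We use Rogers' formula \cite{Ro} in the form given in \cite[Theorem 1.5 and Remark 2.2]{SS2}. Let $U\subset\Q^r$ be a subspace of dimension $e$, and let the columns of $(a_{ik})$ be a basis of $U\cap\Z^r$. For a function $\Phi$ on $(\R^n)^r$ put
\[
I_U(\Phi)=\int_{(\R^n)^e}\Phi\Big(\sum_ka_{1k}x_k,\dots,\sum_ka_{rk}x_k\Big)\,dx_1\cdots dx_e,\qquad I_0(\Phi)=\Phi(0).
\]

\nn\label{rogers}{\bf Theorem} (Rogers){\bf.} \emph{Let $r<n$, and let $\Phi$ be a Borel function which is non-negative, or bounded and rapidly decreasing. Then
\[
\E\sum_{v\in L^r}\Phi(v)=\sum_{U\subset\Q^r}I_U(\Phi).
\]
In the second case both sides converge absolutely.}
\vskip 3mm

Let $h\in L^1\cap L^2(e^udu)$. The case $r=1$ gives $\E W_h=0$. For $r=2$ the plane contributes $(\E S_h)^2$ to $\E S_h^2$, and the lines through $(1,\pm1)$ together contribute $\|h\|^2$. The line through any other primitive $(a_1,a_2)$ with $a_1a_2\neq0$ contributes at most $|a_1a_2|^{-n/2}\|h\|^2$. Hence
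\begin{equation}\label{var}
\E W_h^2=\big(1+O(2^{-n/2})\big)\|h\|^2 .
\end{equation}

\nn{\bf Definition.} Let $A_1,\dots,A_N$, with $N=(n-1)(n+2)/2$, be an orthonormal basis of the traceless symmetric matrices for the form ${\rm tr}(AB)$. We set
\begin{gather*}
D_jH(L)=\frac1{\sqrt{n(n-1)}}\,\frac d{dt}H(e^{tA_j}L)\Big|_{t=0},\qquad
q_j(x)=\sqrt{\frac n{n-1}}\;\frac{x\cdot A_jx}{|x|^2},\\
T_j(g)=\frac12\sum_{v\in L\setminus0}g(u(v))\,q_j(v).
\end{gather*}

\nn\label{calc}{\bf Lemma.} \emph{One has $\sum_jq_j^2=1$. On the unit sphere $q_j$ has mean $0$ and $q_jq_{j'}$ has mean $\delta_{jj'}/N$. For $g\in C_c^\infty(\R)$ one has
\[
D_jS_g=T_j(g'),\qquad D_jS_g^*=-T_j(g')^*,\qquad \sum_jD_jT_j(g)=S_{g'+g}.
\]}

\hd{Proof.}Let $|x|=1$. Then $\sum_j(x\cdot A_jx)^2=1-1/n$, since this is the squared norm of the traceless part of the projection onto $\R x$. For traceless symmetric $A,B$ the spherical mean of $x\cdot Ax$ is $0$, and that of $(x\cdot Ax)(x\cdot Bx)$ is $2\,{\rm tr}(AB)/(n(n+2))$. This proves the first assertions.

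Let $D_j$ act on functions on $\R^n\setminus0$ by the same formula. Then $D_ju=q_j$. As $\sum_jA_j^2$ is $N/n$ times the identity, we get
\[
\sum_jD_jq_j=\frac2{n-1}\sum_j\big(|A_jx|^2-(x\cdot A_jx)^2\big)=\frac{n+2}n-\frac2n=1 .
\]
Together with $(e^{tA}L)^*=e^{-tA}L^*$ this gives the three formulae.\eop

By Theorem \ref{rogers} all these sums lie in $L^4(\mu)$. The invariance of $\mu$ gives
\begin{equation}\label{ibp}
\E\,D_j\big(H\,T_j(g)\big)=0
\end{equation}
for every smooth $H$ with $H,D_jH\in L^2(\mu)$.

\section{The fourth moment integral}

We write $\|\cdot\|_\mu$ for the norm of $L^2(\mu)$. The next theorem says that only the diagonal terms matter in the scalar product of two gradients.

\nn\label{key}{\bf Theorem.} \emph{Let $g,k\in C_c^\infty(\R)$ be supported in $(-\infty,n/5]$. Then
\begin{equation}\label{same}
\Big\|\sum_jT_j(g)T_j(k)-S_{gk}\Big\|_\mu\ll\frac{[g][k]}n .
\end{equation}
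If one of the two functions is supported in $(-\infty,n/20]$, then also
\begin{equation}\label{mixed}
\Big\|\sum_jT_j(g)T_j(k)^*\Big\|_\mu\ll\frac{[g][k]}n .
\end{equation}}

\hd{Proof.}We may assume $[g]=[k]=1$. We normalize the Fourier transform by $\widehat\Phi(z)=\int\Phi(x)e^{-2\pi ix\cdot z}dx$, and use the Babenko--Beckner inequality \cite{Be} in the case
\begin{equation}\label{beck}
\|\widehat\Phi\|_4\le\beta^n\|\Phi\|_{4/3},\qquad \beta=(16/27)^{1/8}<e^{-0.065}.
\end{equation}
Put $g_j(x)=g(u(x))q_j(x)$, and define $k_j$ in the same way. The support of $g_j$ has volume at most $2e^{n/5}$. So Lemma \ref{calc}, H\"older's inequality and \eqref{beck} give
\begin{equation}\label{norms}
\|g_j\|_2=\|\widehat g_j\|_2\ll N^{-1/2},\qquad \|g_j\|_4\ll1,\qquad \|g_j\|_{4/3}\ll e^{n/20},\qquad\|\widehat g_j\|_4\ll e^{-cn},
\end{equation}
and the same for $k_j$. The functions $g_j,k_j,\widehat k_j$ are real, vanish at $0$ and have integral $0$. Each is the product of $q_j$ and a radial function. For $\widehat k_j$ this is the Bochner--Hecke identity, as $x\cdot A_jx$ is harmonic.

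\hd{Step 1. Unfolding.}The function in \eqref{same} equals
\[
\frac14\sum_j\ \sum_{v_1\ne\pm v_2}g_j(v_1)k_j(v_2).
\]
By Poisson summation the function in \eqref{mixed} equals $\frac14\sum_j\sum_{v_1,v_2\in L}g_j(v_1)\widehat k_j(v_2)$. By Theorem \ref{rogers} the squares of the two norms have the form
\begin{equation}\label{unf}
\frac1{16}\sum_{j,j'}\ \sum_{U\subset\Q^4}I_U(\Phi_1\otimes\Phi_2\otimes\Phi_3\otimes\Phi_4).
\end{equation}
In the first case $(\Phi_i)=(g_j,k_j,g_{j'},k_{j'})$, and the subspaces contained in one of the hyperplanes $t_1=\pm t_2$, $t_3=\pm t_4$ are omitted. In the second case $(\Phi_i)=(g_j,\widehat k_j,g_{j'},\widehat k_{j'})$. In both cases $\|\Phi_i\|_2$, $\|\Phi_i\|_4$ and $\|\widehat\Phi_i\|_4$ are $O(1)$.

If $U$ lies in a coordinate hyperplane, then $I_U=0$ because $\Phi_i(0)=0$. If $U$ contains a coordinate axis, then $I_U=0$ because $\int\Phi_i=0$. We discard these subspaces. Since there are only $N^2$ pairs $j,j'$, we may also discard any family of subspaces with $\sum|I_U|\ll e^{-cn}$.

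\hd{Step 2. Subspaces of dimension one and three.}These are $\Q a$ and $a^\perp$, for primitive $a\in\Z^4$ with $a_1a_2a_3a_4\ne0$. We have
\[
I_{\Q a}=\int\prod_i\Phi_i(a_ix)\,dx,\qquad I_{a^\perp}=\int\prod_i\widehat\Phi_i(a_iz)\,dz .
\]
For the second formula, complete a basis of $a^\perp\cap\Z^4$ to a basis of $\Z^4$ and apply Fourier inversion in the variable $\sum a_iv_i$. By H\"older's inequality the two integrals are bounded by $|a_1a_2a_3a_4|^{-n/4}$ times $\prod\|\Phi_i\|_4$ and $\prod\|\widehat\Phi_i\|_4$ respectively. By \eqref{norms} these products are $O(e^{-cn})$, except for $\prod\|\Phi_i\|_4$ in the first case. But there $a_1\ne\pm a_2$, so $|a_1a_2|\ge2$. In every case the sum over $a$ is $O(e^{-cn})$.

\hd{Step 3. Planes which do not split.}Let $\dim U=2$. Denote the rows of $(a_{ik})$ by $r_1,\dots,r_4\in\Z^2$, and put $p_{ik}=\det(r_i,r_k)$. These Pl\"ucker coordinates determine $U$. By Step 1 no row vanishes and no three rows are parallel. So there are zero, one or two parallel pairs.

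Suppose that there is none, and put $p=\max(|p_{12}p_{34}|,|p_{13}p_{24}|,|p_{14}p_{23}|)$. The relation $p_{12}p_{34}-p_{13}p_{24}+p_{14}p_{23}=0$ forces $p\ge2$. The Cauchy--Schwarz inequality for the pairing which realizes $p$ gives $|I_U|\le p^{-n/2}\prod\|\Phi_i\|_2$. At most $(2p)^6$ planes have a given $p$. The sum is therefore $O(2^{-n/2})$.

Suppose that there is exactly one parallel pair. After renumbering and a change of basis the rows are $(a_1,0)$, $(a_2,0)$, $(a_3,b_3)$, $(a_4,b_4)$. The five integers $a_1,a_2,b_3,b_4$ and $p=p_{34}$ are non-zero and determine $U$. Fourier inversion gives
\[
\int\Phi_3(a_3x+b_3y)\Phi_4(a_4x+b_4y)\,dy=\widehat\Psi(-px),\qquad \Psi(z)=\widehat\Phi_3(b_4z)\widehat\Phi_4(-b_3z).
\]
By H\"older's inequality and \eqref{beck},
\begin{align*}
|I_U|&\le\|\Phi_1(a_1\cdot)\Phi_2(a_2\cdot)\|_{4/3}\;|p|^{-n/4}\beta^n\|\Psi\|_{4/3}\\
&\le\beta^n|a_1a_2b_3b_4p|^{-n/4}\,\|\Phi_1\|_2\|\Phi_2\|_4\|\widehat\Phi_3\|_2\|\widehat\Phi_4\|_4 .
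\end{align*}
The sum is $O(\beta^n)$.

\hd{Step 4. Split planes.}If there are two parallel pairs, then $U$ is the direct sum of two lines in complementary coordinate planes. So $I_U$ is a product of two integrals of the form
\[
J_{ik}=\int\Phi_i(ax)\Phi_k(bx)\,dx,\qquad |J_{ik}|\ll|ab|^{-n/2}N^{-1},
\]
with coprime non-zero integers $a,b$. The products $J_{13}J_{24}$ and $J_{14}J_{23}$ vanish unless $j=j'$, by the orthogonality of the $q_j$. They contribute $O(N\cdot N^{-2})=O(n^{-2})$ to \eqref{unf}.

It remains to treat $J_{12}J_{34}$. In the first case $|ab|\ge2$, and the sum is exponentially small. In the second case one of $\|g_j\|_{4/3}$ and $\|k_j\|_{4/3}$ is $O(e^{n/80})$, by the extra assumption on the supports. Hence
\[
|J_{12}|\le|ab|^{-n/4}\beta^n\|g_j\|_{4/3}\|k_j\|_{4/3}\ll|ab|^{-n/4}\beta^ne^{n/16}.
\]
As $1/16<0.065$, this sum is exponentially small too.\eop

\section{Weighted integrals}

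We fix a weight and prove Theorems A and B. Choose a smooth $\psi:\R\to[0,1]$ with $|\psi'|\le2$, equal to $1$ for $u\le n/5-1$ and to $0$ for $u\ge n/5$. For smooth $h$ with compact support in $(-\infty,0.18n]$ we put
\[
k(u)=\psi(u)\,e^{f(u)-u}\int_{-\infty}^uh(t)e^{t-f(t)}dt,\qquad \Gamma_hH=\sum_jT_j(k)\,D_jH .
\]
The function $k$ is smooth with compact support in $(-\infty,n/5]$, and
\begin{equation}\label{ode}
k'+k-f'k=h+\langle h\rangle_f\,\psi'e^{-u}.
\end{equation}
We have $|k(u)|\le e\int_0^\infty|h(u-t)|e^{-t}dt$ and $\|h(\cdot-t)\|=e^{t/2}\|h\|$. Therefore $[k]\ll[h]$.

\nn\label{stein}{\bf Proposition.} \emph{For smooth $H$ with $H,D_jH\in L^2(\mu)$ we have
\begin{equation}\label{st1}
\E\big[e^{-S}H\,(S_h-\langle h\rangle_f)\big]=-\E\big[e^{-S}\,\Gamma_hH\big]+\tO\big([h]\,\|H\|_\mu/n\big).
\end{equation}
Moreover, for $1\le i\le m$,
\begin{equation}\label{st2}
\big\|\Gamma_hY_i+\langle h_i,h\rangle\big\|_\mu+\big\|\Gamma_hY_i^*\big\|_\mu=\tO([h]/n).
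\end{equation}}

\hd{Proof.}Apply \eqref{ibp} to $e^{-S}H$ and $k$, and sum over $j$. By Lemma \ref{calc} this gives
\[
\E\big[e^{-S}H\,(S_{k'+k}-\Gamma_hS)\big]=-\E\big[e^{-S}\,\Gamma_hH\big].
\]
Theorem \ref{key} shows that $\|\Gamma_hS-S_{f'k}\|_\mu=\tO([h]/n)$. By \eqref{ode},
\[
S_{k'+k-f'k}=S_h-\langle h\rangle_f+\langle h\rangle_f\,W_{\psi'e^{-u}} .
\]
Here $|\langle h\rangle_f|\le e^{0.09n}\|h\|$, while $\|W_{\psi'e^{-u}}\|_\mu\ll e^{-n/10}$ by \eqref{var}. Since $e^{-S}\le1$, we obtain \eqref{st1}.

The bound for $\Gamma_hY_i^*$ is \eqref{mixed}. By \eqref{same} we may replace $\Gamma_hY_i$ by $S_{h_i'k}$. As $f$ and $\psi'$ vanish on the support of $h_i$, the mean of this function is
\[
\int h_i'k\,e^udu=-\int h_i(k'+k)\,e^udu=-\langle h_i,h\rangle .
\]
By \eqref{var} its standard deviation is $\ll\|k\|\sup|h_i'|=\tO([h]/n)$.\eop

The map $L\mapsto L^*$ fixes $S$ and exchanges $Y$ and $Y^*$. So each statement about $S_h$ has a counterpart for $S_h^*$.

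\hd{Proof of Theorem A.}Let $\mathcal N$ have law $\gamma$ and be independent of $L$, and let $(C_{ik})$ be its covariance matrix. Denote partial derivatives of $F$ by subscripts. Taking the mean over $\mathcal N$ as well, put
\[
\Psi(t)=\E\big[e^{-S}F(\Y_t)\big],\qquad \Y_t=\sqrt t\,\Y+\sqrt{1-t}\,\mathcal N .
\]
Gaussian integration by parts gives, for $0<t<1$,
\[
2\Psi'(t)=\sum_{i=1}^{2m}\E\Big[e^{-S}\Big(t^{-1/2}\,\Y_i\,F_i(\Y_t)-\sum_kC_{ik}F_{ik}(\Y_t)\Big)\Big],
\]
where $\Y_i$ is the $i$-th coordinate of $\Y$. For $i\le m$ we have $\Y_i=S_{h_i}-\langle h_i\rangle_f$. Fix $\mathcal N$ and use Proposition \ref{stein} with $h=h_i$ and $H=F_i(\Y_t)$. By the chain rule,
\[
\E\big[e^{-S}\,\Y_i\,F_i(\Y_t)\big]=\sqrt t\,\sum_kC_{ik}\,\E\big[e^{-S}F_{ik}(\Y_t)\big]+\tO(1/n).
\]
By duality the same holds for $i>m$. Thus $\Psi'(t)=\tO(t^{-1/2}/n)$, and we integrate from $0$ to $1$.\eop

\hd{Proof of Theorem B.}Proposition \ref{stein} with $H=F(\Y)$ gives
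\begin{equation}\label{first}
\E\big[\rho\,(S_g-\langle g\rangle_f)\big]=\tO\big([g]/n+\max_i|\langle h_i,g\rangle|\big)
\end{equation}
for every smooth $g$ with compact support in $(-\infty,0.18n]$. The case $g=h$ is the first claim.

Now put $R=S_h-\langle h\rangle_f$, so that $\|R\|_\mu=\tO(1)$, and take $H=F(\Y)R$ in \eqref{st1}. We have
\[
\Gamma_hH=F(\Y)\,\Gamma_hS_h+R\,\Gamma_hF(\Y).
\]
By \eqref{st2} and orthogonality, $\|\Gamma_hF(\Y)\|_\mu=\tO(1/n)$. By \eqref{same}, $\|\Gamma_hS_h-S_{h'k}\|_\mu=\tO(1/n)$. Hence
\[
\E[\rho R^2]=-\E[\rho\,S_{h'k}]+\tO(1/n).
\]
We apply \eqref{first} to $g=h'k$. Here $[g]=\tO(1)$ and $|\langle h_i,g\rangle|\le\|h'\|\,\|k\|\sup|h_i|=\tO(1/n)$. Finally
\[
-\langle h'k\rangle_f=\int h\,(ke^{u-f})'\,du=\langle h^2\rangle_f ,
\]
which gives the second claim.\eop

\section{The zeta function and its Gaussian part}

Put $G(s,\xi)=\int_1^\infty e^{-\xi t}t^{s-1}dt$. Splitting the Mellin transform of the theta function at $t=1$ gives the classical formula
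\[
\pi^{-s}\Gamma(s)E(L,s)=\sum_{v\in L\setminus0}G(s,\pi|v|^2)-\frac1{n/2-s}+\sum_{v\in L^*\setminus0}G\big(\tfrac n2-s,\pi|v|^2\big)-\frac1s .
\]
For $0<s<n/2$ each fraction is the integral over $\R^n$ of the function summed before it. We have $\pi|x|^2=\xi(u(x))$, where
\[
\xi(u)=\xi_0e^{2u/n},\qquad \xi_0=\big(2\Gamma(n/2+1)\big)^{2/n}\sim n/(2e).
\]
For $0\le\sigma\le1/2$ we write $s=n/4+n\sigma/2$ and $K(\sigma)=\Gamma(s)\xi_0^{-s}$, and define functions of $u$ by
\[
a_\sigma=\frac{G(s,\xi)}{K(\sigma)},\qquad b_\sigma=\frac{G(n/2-s,\xi)}{K(\sigma)},\qquad e_\sigma=e^{-(1/2+\sigma)u}.
\]
For $\sigma<1/2$ the value $E(L,s)$ is then a positive multiple of
\[
Z(\sigma)=W_{a_\sigma}+W^*_{b_\sigma},
\]
and $E(L,n/2-s)$ is a positive multiple of $Z^*(\sigma)$.

\nn\label{mesh}{\bf Definition.} Let $m=\lceil\ell^5\rceil$, and let $2\ell=u_0<\dots<u_m=n/20$ be a geometric progression. Its ratio is $1+\delta$ with $\delta\sim\ell^{-4}$, and $\Delta_i=u_i-u_{i-1}\gg\ell^{-3}$. Choose smooth functions $0\le\psi_i\le1$ supported in $(u_{i-1},u_i)$, equal to $1$ on a subinterval of length $(1-\delta)\Delta_i$, with $|\psi_i'|\ll1/(\delta\Delta_i)$. Let $h_i$ be the positive multiple of $e^{-u/2}\psi_i$ with $\|h_i\|=1$. Let $P$ be the orthogonal projection onto the span of the $h_i$.
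\vskip 3mm

The $h_i$ are orthonormal, with $\|h_i'\|\ll\ell^5$ and $|h_i|,|h_i'|\ll\ell^9/n$. So they satisfy condition i) of Definition \ref{defw}, and $\gamma$ is the standard Gaussian measure. We use the same letter for the standard Gaussian measure on $\R^m$. For $y,y^*\in\R^m$ we set
\[
y(h)=\sum_iy_i\langle h,h_i\rangle,\qquad M(\sigma)=y(a_\sigma)+y^*(b_\sigma),\qquad M^*(\sigma)=y^*(a_\sigma)+y(b_\sigma).
\]
Take a smooth partition of unity $1=\chi_-+\chi+\chi_+$ with derivatives $O(1)$ and with supports in $(-\infty,-3]$, $[-4,0.18n]$ and $[0.18n-1,\infty)$. Put
\[
r_\sigma=\chi a_\sigma-Pa_\sigma,\qquad \tilde r_\sigma=\chi b_\sigma-Pb_\sigma,\qquad Z_\pm=W_{\chi_\pm a_\sigma}+W^*_{\chi_\pm b_\sigma}.
\]
Then $r_\sigma$ and $\tilde r_\sigma$ are orthogonal to all $h_i$. With $M$ evaluated at $(y,y^*)=\Y$, we have
\begin{equation}\label{dec}
Z=M+W_{r_\sigma}+W^*_{\tilde r_\sigma}+Z_-+Z_+ .
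\end{equation}
Finally we abbreviate
\[
w=\sigma+\frac1n,\qquad\partial=w\frac d{d\sigma},\qquad\Sigma=[\ell^2/n,\ell^{-5}],\qquad\eta=\ell^{-1/4}.
\]
The interval $\Sigma$ is the central range. The following estimates are elementary, and we prove them in the appendix.

\nn\label{kern}{\bf Lemma.} \emph{Let $0\le\sigma\le1/2$ and $d\in\{0,1\}$.
\begin{itemize}
\item[a)] One has $0\le a_\sigma\le e_\sigma$ and $0\le b_\sigma\le e_0$. For $u\le n/20$ one has $a_\sigma\ge e_\sigma/2$.
\item[b)] On $[-4,0.18n]$ the functions $\partial^da_\sigma$, $\partial^db_\sigma$ and their first derivatives in $u$ are $O(e^{-(1+w)u/2})$.
\item[c)] $\|\chi_+\partial^da_\sigma\|+\|\chi_+\partial^db_\sigma\|\ll e^{-cn}$.
\item[d)] For $\sigma\in\Sigma$ one has $\|\chi\,\partial^db_\sigma\|\ll1/n$ and
\[
w\|\partial^dr_\sigma\|^2+w\big\|\partial^d(e_\sigma1_{u>0}-Pa_\sigma)\big\|^2\ll\ell^{-4}.
\]
\end{itemize}}

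By b), the functions $\sqrt w\,\partial^dr_\sigma$ and $\sqrt w\,\partial^d\tilde r_\sigma$ have norm $O(1)$ and satisfy the hypotheses of Theorem B. Also by b),
\begin{equation}\label{lip}
\sqrt w\,\big(|y(a_\sigma)|+|y(b_\sigma)|\big)\ll|y| .
\end{equation}
To control suprema in $\sigma$ we use Sobolev's inequality
\begin{equation}\label{sob}
\sup_JR^2\le2\int_J\big(R^2+(\partial R)^2\big)\frac{d\sigma}w .
\end{equation}
It holds for $C^1$ functions $R$ on any interval $J$ on which $\log w$ varies by at least $1$. We apply it to $R$ and to $\sqrt wR$, noting that $\partial(\sqrt wR)=\sqrt w(\partial R+R/2)$.

For an interval $J\subset\Sigma$ and $\kappa\in\R$ put
\[
A_J(\kappa)=\{y\in\R^m:\ \sqrt w\,y(a_\sigma)\le\kappa\eta\ \text{ for all }\sigma\in J\}.
\]
If $J$ is empty, this is $\R^m$.

\nn\label{gauss}{\bf Proposition.} \emph{For fixed $\kappa$, uniformly for $J=[\sigma_-,\sigma_+]\subset\Sigma$, one has
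\[
\gamma(A_J(\kappa))=(\sigma_-/\sigma_+)^{3/16}\,n^{o(1)}.
\]}

\hd{Proof. Step 1. Translations.}We use an argument of Aurzada and Dereich \cite{AD}. For a Borel set $A$, a vector $\theta$ and $q>1$, H\"older's inequality gives
\[
\gamma(A+\theta)\le\gamma(A)^{1-1/q}e^{(q-1)|\theta|^2/2}.
\]
Optimizing in $q$, and exchanging the roles of $A$ and $A+\theta$, we get in any dimension
\begin{equation}\label{shift}
\Big|\sqrt{-2\log\gamma(A+\theta)}-\sqrt{-2\log\gamma(A)}\Big|\le|\theta| .
\end{equation}
So a translation of length $o(\sqrt\ell)$ changes a measure $\ge1/n$ by a factor $n^{o(1)}$.

Let $I\subset[2\ell,n/20]$ be an interval which contains some $[x,2x]$. Let $\theta_I\in\R^m$ have $i$-th coordinate $\sqrt\delta$ if $u_i\in I$, and $0$ otherwise. Lemma \ref{kern} a) gives $\langle a_\sigma,h_i\rangle\gg\sqrt{\delta u_i}\,e^{-\sigma u_i}$, and $\gg1/\delta$ of the $u_i$ lie in $[x,2x]$. Therefore
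\begin{equation}\label{theta}
|\theta_I|^2\ll\log\frac{\max I}{\min I},\qquad\theta_I(a_\sigma)\gg\sqrt x\,e^{-2\sigma x}.
\end{equation}
For $I=[2\ell,n/20]$ and $x=1/\sigma$ we find $\sqrt w\,\theta_I(a_\sigma)\gg1$ on $\Sigma$. Thus, for fixed $\kappa'<\kappa$, a translation of length $O(\eta\sqrt\ell)=o(\sqrt\ell)$ maps $A_J(\kappa)$ into $A_J(\kappa')$.

\hd{Step 2. The stationary process.}Let $\mathsf W$ be the isonormal Gaussian process on $L^2(e^udu)$. The process $X(\sigma)=\mathsf W(e_\sigma1_{u>0})$ is smooth and has covariance $1/(\sigma+\sigma')$. Its correlation is $1/\cosh(\frac12\log(\sigma/\sigma'))$. By the Proposition in the Introduction, it is negative on $J$ with probability
\[
p_J\asymp(\sigma_-/\sigma_+)^{3/16}\ge n^{-3/16}.
\]
The vector $y=(\mathsf W(h_i))$ has law $\gamma$, and $y(a_\sigma)=\mathsf W(Pa_\sigma)$. By Lemma \ref{kern} d) and \eqref{sob}, the supremum of $w\,(y(a_\sigma)-X(\sigma))^2$ over $\Sigma$ has mean $O(\ell^{-3})$. By the Borell--TIS inequality \cite[Theorem 2.1.1]{AT}, it exceeds $\eta^2$ with probability at most $2\exp(-c\eta^2\ell^3)\le1/n$. Hence
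\[
\gamma(A_J(-2))\le p_J+1/n,\qquad\gamma(A_J(1))\ge p_J-1/n .
\]
The claim now follows from Step 1.\eop

For the end ranges we put
\[
\lambda=\log\ell,\qquad V=\ell\,\lambda^{-1/4},\qquad\sigma_1=\lambda^{1/2}/\ell .
\]

\nn{\bf Definition.} A function $R$ on $[0,1/2]$ is \emph{tame} if
\[
\sqrt wR\le\lambda\ \text{ outside }\Sigma,\qquad R\le\sqrt V\lambda^{-1/16}\ \text{ on }[\sigma_1,\tfrac12],\qquad R\le\lambda^{3/4}\ \text{ on }[\tfrac1\lambda,\tfrac12].
\]

\nn\label{tame}{\bf Lemma.} \emph{Let $R$ be a random $C^1$ function on $[0,1/2]$ such that $wR^2$ and $w(\partial R)^2$ have mean $O(1)$, uniformly in $\sigma$. Then $R$ is tame with probability $1-o(1)$.}

\hd{Proof.}On each of the two components of $[0,1/2]\setminus\Sigma$ the variation of $\log w$ is $\asymp\lambda$. By \eqref{sob} the supremum of $wR^2$ there has mean $O(\lambda)$. Likewise the supremum of $R^2$ on $[x,1/2]$ has mean $O(1/x)$, for $x=\sigma_1$ and for $x=1/\lambda$. By Markov's inequality the three conditions fail with probabilities $O(\lambda^{-1})$, $O(\lambda^{-1/8})$ and $O(\lambda^{-1/2})$.\eop

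\nn\label{good}{\bf Proposition.} \emph{For $\tau,\tau^*\in[0,1/2]$ put
\[
p=\big((\tau+1/n)(\tau^*+1/n)\big)^{3/16},\qquad J=\Sigma\cap[\tau,\tfrac12],\qquad J^*=\Sigma\cap[\tau^*,\tfrac12].
\]
There is a closed set $A\subset\R^{2m}$ with $\gamma(A)\ge p\,n^{-o(1)}$, uniformly in $\tau,\tau^*$, on which $M$ is tame and
\[
\sqrt wM\le-2\eta\ \text{ on }J,\qquad\sqrt wM\le-3\lambda\ \text{ on }[0,\sigma_1]\setminus\Sigma,
\]
and on which the same holds for $M^*$ and $J^*$.}

\hd{Proof.}The set $A'=A_J(-3)\times A_{J^*}(-3)$ has measure $p\,n^{o(1)}$ by Proposition \ref{gauss}. This remains true if $J$ is empty, since then $\tau>\ell^{-5}$, and likewise for $J^*$. Let $A''$ be the set where $M$ and $M^*$ are tame and where $\sqrt w\,y(b_\sigma)$ and $\sqrt w\,y^*(b_\sigma)$ are at most $\eta$ on $\Sigma$. By Lemmas \ref{kern} and \ref{tame} and by \eqref{sob}, $\gamma(A'')=1-o(1)$.

The functions $a_\sigma$, $b_\sigma$ and $h_i$ are non-negative. So both sets are stable under decreasing any coordinate, and Harris' inequality \cite{Ha} gives $\gamma(A'\cap A'')\ge\gamma(A')\gamma(A'')$. Now put
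\[
A=(A'\cap A'')-(\theta,\theta),\qquad\theta=\ell^{1/4}\big(\theta_{[2\ell,\,2\ell^5]}+\theta_{[n/(100\ell^2),\,n/20]}\big).
\]
As $|\theta|\ll\ell^{1/4}\lambda^{1/2}$, the bound for $\gamma(A)$ follows from \eqref{shift}.

The translation lowers $M$, so tameness and the inequality on $J$ are preserved. For $\ell^{-5}\le\sigma\le\sigma_1$ use \eqref{theta} with $x=\max(2\ell,1/\sigma)$. For $\sigma\le\ell^2/n$ use it with $x=1/(40w)$. In both ranges $\sqrt w\,\theta(a_\sigma)\gg\ell^{1/4}e^{-4\sqrt\lambda}$, so $\sqrt w\,\theta(a_\sigma)\ge4\lambda$ for large $n$. Before the translation we had $\sqrt wM\le\lambda$ there. This proves the last inequality, and $M^*$ is treated in the same way.\eop

\section{Proof of the Main Theorem}

Put $\tau=2\alpha/n$ and $\tau^*=2\alpha^*/n$, and let $p,J,J^*$ be as in Proposition \ref{good}. Note that $p\ge n^{-3/8}$. Since $E(L,s)$ is negative near both ends of $(0,n/2)$, the event in \eqref{main} is
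\[
\mathcal E=\{Z<0\text{ on }[\tau,\tfrac12)\ \text{ and }\ Z^*<0\text{ on }[\tau^*,\tfrac12)\}.
\]
We have to show that $\mu(\mathcal E)=p\,n^{o(1)}$. All estimates below are uniform in $\tau$ and $\tau^*$.

For $A\subset\R^{2m}$ let $F_A$ be a function as in Definition \ref{defw} ii) which equals $1$ on $A$ and vanishes at distance more than $1/\ell$ from $A$. To obtain one, convolve the indicator of the $1/(2\ell)$-neighbourhood of $A$ with a product mollifier on a centred cube of diameter $1/\ell$. Its first and second partial derivatives are $O(m\ell^2)=O(\ell^7)$.

\nn\label{lower}{\bf Theorem.} \emph{One has $\mu(\mathcal E)\ge p\,n^{-o(1)}$.}

\hd{Proof. Step 1. A change of measure.}Take $A$ from Proposition \ref{good}. Choose $f$ as in Definition \ref{defw} iii), equal to $1$ on $[0,\log V]$ and supported in $[-1,\log V+1]$. Jensen's inequality gives $\E e^{-S}\ge e^{-2eV}=n^{-o(1)}$. For $\rho=F_A(\Y)e^{-S}$, Theorem A then gives
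\[
\E\rho\ge p\,n^{-o(1)} .
\]
Let $\nu$ be the probability measure $\rho\mu/\E\rho$. As $\rho\le1$, it suffices to prove $\nu(\mathcal E)\ge1/2$. After division by $\E\rho$ the errors in Theorem B are $O(n^{-1/2})$.

\hd{Step 2. Very short vectors.}Apply the first formula of Theorem B to functions $0\le h\le1$ with $|h'|\le2$, equal to $1$ on $[-x,-3]$ and supported in $[-x-1,-2]$. Let $x\to\infty$. With $\nu$-probability at least $1-2e^{-2}-o(1)$, neither $L$ nor $L^*$ has a non-zero vector with $u\le-3$. In that case $Z_-\le0$ and $Z_-^*\le0$ for all $\sigma<1/2$.

\hd{Step 3. The remainder.}On the support of $f$ we have $r_\sigma=a_\sigma$ and $\tilde r_\sigma=b_\sigma$. So \eqref{dec} can be written as $Z=M+R-B+Z_-$, with
\begin{align*}
R&=\big(S_{r_\sigma}-\langle r_\sigma\rangle_f\big)+\big(S^*_{\tilde r_\sigma}-\langle\tilde r_\sigma\rangle_f\big)+Z_+,\\
B&=\int(1-e^{-f})(a_\sigma+b_\sigma)\,e^udu\ \gg\ \int_0^{\log V}e^{(1/2-\sigma)u}du .
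\end{align*}
Thus $B\gg\lambda$ for all $\sigma$, and $B\gg\sqrt V$ for $\sigma\le1/\lambda$.

We apply Theorem B to $\sqrt w\,\partial^dr_\sigma$ and $\sqrt w\,\partial^d\tilde r_\sigma$ for $d=0,1$, using $\langle h^2\rangle_f\le\|h\|^2$. We bound $\partial^dZ_+$ by \eqref{var} and Lemma \ref{kern} c). It follows that the $\nu$-mean of $w(\partial^dR)^2$ is $O(1)$ for all $\sigma$, and $O(\ell^{-4})$ for $\sigma\in\Sigma$. By Lemma \ref{tame} and \eqref{sob}, with $\nu$-probability $1-o(1)$ the function $R$ is tame and $\sqrt w|R|\le\eta$ on $\Sigma$. The same holds for $R^*$.

\hd{Step 4. The sign.}The events of Steps 2 and 3 hold together with $\nu$-probability at least $1/2$. Moreover $\Y$ lies within $1/\ell$ of $A$, $\nu$-almost surely. By Proposition \ref{good} and \eqref{lip} we then have
\begin{align*}
\sqrt wZ&\le-2\eta+O(1/\ell)+\eta&&\text{on }J,\\
\sqrt wZ&\le-3\lambda+O(1/\ell)+\lambda&&\text{on }[0,\sigma_1]\setminus\Sigma,\\
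Z&\le2\sqrt V\lambda^{-1/16}+O(1)-c\sqrt V&&\text{on }[\sigma_1,1/\lambda],\\
Z&\le2\lambda^{3/4}+O(1)-c\lambda&&\text{on }[1/\lambda,1/2).
\end{align*}
All right hand sides are negative for large $n$, and the four sets cover $[\tau,1/2)$. The same argument applies to $Z^*$.\eop

\nn\label{upper}{\bf Theorem.} \emph{One has $\mu(\mathcal E)\le p\,n^{o(1)}$.}

\hd{Proof.}We take $f=0$ and look only at $\sigma\in\Sigma$. Choose a smooth partition of unity $1=\chi_1+\chi_2+\chi_3$ with derivatives $O(1)$ and with supports in $(-\infty,2\ell]$, $[2\ell-1,n/20]$ and $[n/20-1,\infty)$. Then \eqref{dec} becomes
\begin{gather*}
Z=Y(a_\sigma)+R_1+R_2+R_3+Z_-,\\
R_1=W_{\chi_1r_\sigma},\qquad R_2=W_{\chi_2r_\sigma},\qquad R_3=W_{\chi_3r_\sigma}+W^*_{\chi b_\sigma}+Z_+ .
\end{gather*}
Lemma \ref{kern} a) gives $Z_-\ge-6$ for every lattice.

\hd{Step 1. The terms $R_2$ and $R_3$.}The projection $P$ acts on each interval $[u_{i-1},u_i]$ separately. So $\|\chi_3\partial^dr_\sigma\|$ is at most the norm of $\chi\,\partial^da_\sigma$ on $u\ge n/21$, which is $O(1/n)$ by Lemma \ref{kern} b). With parts c) and d) and \eqref{var} we get $\E(\partial^dR_3)^2\ll n^{-2}$.

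Next let $h=\sqrt w\,\chi_2\,\partial^dr_\sigma$. We have $\|h\|\ll\ell^{-2}$, and the single function $h$ satisfies condition i) of Definition \ref{defw}. Let $0\le\varphi\le1$ be a fixed smooth function, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Put $F(x)=x^2\varphi(\ell x)$. For a centred Gaussian variable of variance $\|h\|^2$, the mean of $x^2-F(x)$ is $O(e^{-c\ell^2})$. So Theorem A, applied to $h$ alone, and \eqref{var} give
\[
\E\big[W_h^2-F(W_h)\big]=\tO(1/n).
\]
Hence $w(\partial^dR_2)^2=W_h^2$ is at most $4\ell^{-2}$ plus a non-negative variable of mean $\tO(1/n)$. By \eqref{sob}, $\sup_\Sigma wR_2^2$ is at most $O(1/\ell)$ plus such a variable.

By Markov's inequality there is a set $\mathcal B$ of measure $\tO(1/n)$ outside of which
\[
\sqrt w\,|R_2+R_3|\le\eta\quad\text{and}\quad\sqrt w\,|R_2^*+R_3^*|\le\eta\qquad\text{on }\Sigma .
\]

\hd{Step 2. The term $R_1$.}Put $\Xi=1+\sup_\Sigma|R_1|+\sup_\Sigma|R_1^*|$. The functions $\chi_1\partial^dr_\sigma$ vanish on the supports of the $h_i$ from Definition \ref{mesh}. By Lemma \ref{kern} b) they have norm $O(\sqrt\ell)$ and satisfy the hypotheses of Theorem B. By \eqref{sob} and Theorems B and A, we get for every $A\subset\R^{2m}$
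\begin{equation}\label{xi}
\E\big[F_A(\Y)\,\Xi^2\big]\ll\ell^2\int F_A\,d\gamma+\tO(1/n).
\end{equation}

\hd{Step 3. A dyadic decomposition.}For $t=1,2,4,\dots$ let $\mathcal E_t$ be the part of $\mathcal E\setminus\mathcal B$ on which $t\le\Xi<2t$. Put
\[
J_t=J\cap[0,(\ell t)^{-2}],\qquad J_t^*=J^*\cap[0,(\ell t)^{-2}].
\]
On $\mathcal E_t$ we have $\sqrt w\,Y(a_\sigma)\le\eta+O(t\sqrt w)\le2\eta$ for $\sigma\in J_t$, and similarly for $Y^*$. So $\Y$ lies in $A=A_{J_t}(2)\times A_{J^*_t}(2)$. By \eqref{lip} the function $F_A$ vanishes outside $A_{J_t}(3)\times A_{J^*_t}(3)$. Proposition \ref{gauss} gives
\[
\gamma(A_{J_t}(3))\le\big((\tau+1/n)\,t^2\big)^{3/16}n^{o(1)}
\]
uniformly in $t$. If $J_t$ is empty this is still true, because then $(\tau+1/n)t^2\ge\ell^{-7}$. From \eqref{xi} we obtain
\[
\mu(\mathcal E_t)\le t^{-2}\,\E\big[F_A(\Y)\,\Xi^2\big]\le t^{-2}\big(p\,t^{3/4}n^{o(1)}+\tO(1/n)\big).
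\]
We sum over $t$ and add $\mu(\mathcal B)$. As $p\ge n^{-3/8}$, the claim follows.\eop

\hd{Proof of the Main Theorem.}We have $\tau+1/n\asymp(1+\alpha)/n$, and the same for $\tau^*$. So Theorems \ref{lower} and \ref{upper} give \eqref{main}. The first assertion is the case $\alpha=\alpha^*=0$, because $E(L,s)>0$ for $s>n/2$.\eop

\section{Remarks towards a determination of the factor $n^{o(1)}$}

Our proof bounds the factor $n^{o(1)}$ in the Main Theorem from above by $\exp(C\ell^{3/4})$ and from below by $\exp(-C\ell\lambda^{-1/4})$. The first loss comes from the translation in Proposition \ref{gauss}. The second comes from the factor $e^{-S}$, which we used to force the sign of $Z$ where the short vectors dominate.

The errors in Theorems A and B are much smaller than these losses, and for the stationary process the persistence probability is known up to a factor $1+o(1)$ \cite{FTZ}. One may therefore ask whether the probability of no positive real zero is asymptotic to a constant times $n^{-3/8}$. We have not proved this. It would need a precise treatment of the two end ranges, $\sigma\asymp1$ and $\sigma\asymp1/n$. Our argument is asymptotic and makes no statement about small dimensions.

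\appendix

\section{Appendix: The kernels $a_\sigma$ and $b_\sigma$}

Here we give the proof of Lemma \ref{kern}.

\hd{Proof. 1.}We have $a_\sigma=e_\sigma Q(s,\xi)$, where
\[
Q(s,\xi)=\frac1{\Gamma(s)}\int_\xi^\infty e^{-t}t^{s-1}dt\in[0,1].
\]
By Stirling's formula,
\[
\frac{K'(\sigma)}{K(\sigma)}=\frac n2\Big(\log\frac{2es}n+o(1)\Big)\in[0.15n,\,n].
\]
Since $G$ increases with its first argument, this gives
\begin{equation}\label{bb}
0\le b_\sigma\le e^{-0.15n\sigma}a_0\le e^{-0.15n\sigma}e_0 .
\end{equation}

\hd{2.}Let $u\ge-4$, so that $\xi\ge n/6$. For $0\le z\le n/2$ we have
\[
\xi\,G(z+1,\xi)=z\,G(z,\xi)+e^{-\xi},\qquad e^{-\xi}\ll\xi\,G(z,\xi).
\]
Hence $0\le\frac{d}{dz}G(z,\xi)\le G(z+1,\xi)\ll G(z,\xi)$. As $nw\ge1$, we get for $d=0,1$
\begin{equation}\label{dd}
|\partial^da_\sigma|\ll nw\,a_\sigma,\qquad|\partial^db_\sigma|\ll nw\,b_\sigma\ll e^{-nw/10}e^{-u/2}.
\end{equation}
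This proves the bound in b) for $\partial^db_\sigma$ and the first claim of d). It also proves the bound in b) for $\partial^da_\sigma$ on $[n/20,0.18n]$, where $nw\le20wu$ and $e^{-\sigma u}\asymp e^{-wu}$.

\hd{3.}For $u\le n/20$ we have $\xi\le0.21n\le0.84s$. We use the series
\[
1-Q(s,\xi)=e^{-\xi}\sum_{j\ge0}\frac{\xi^{s+j}}{\Gamma(s+j+1)} .
\]
Its first term is at most $(0.84\,e^{0.16})^s\le e^{-cn}$, and consecutive terms have ratio at most $0.84$. This completes a). For $u\ge-4$, differentiation in $s$ multiplies the $j$-th term by $O(\ell+j)$. So on $[-4,n/20]$
\begin{equation}\label{aa}
\partial^da_\sigma=\big((-wu)^d+O(e^{-cn})\big)\,e_\sigma ,
\end{equation}
which gives the bound in b) for $\partial^da_\sigma$ on this interval too.

The derivatives in $u$ are
\[
a_\sigma'=-(\tfrac12+\sigma)a_\sigma-g_\sigma,\qquad b_\sigma'=-(\tfrac12-\sigma)b_\sigma-g_\sigma,\qquad g_\sigma=\frac{2e^{-\xi}}{nK(\sigma)} .
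\]
On $[-4,0.18n]$ we have $\xi\ll n$. Hence $g_\sigma\ll b_\sigma$ and $|\partial^dg_\sigma|\ll nw\,b_\sigma$. Together with \eqref{dd} this completes b).

\hd{4.}By \eqref{bb} and \eqref{dd}, part c) follows once we know $\|\chi_+a_\sigma\|\ll e^{-cn}$ for all $\sigma$. For $\sigma\ge0.01$ this follows from $a_\sigma\le e_\sigma$. For $\sigma\le0.01$ we have $s\le0.255n$, while $\xi\ge0.263n$ on the support of $\chi_+$. With $x=\xi/s\ge1.03$, Chernoff's bound gives $Q(s,\xi)\le(xe^{1-x})^s\le e^{-c\xi}$. This is sufficient.

\hd{5.}Finally let $\sigma\in\Sigma$, so that $w\le2\sigma$. We estimate the two squared norms in d) on three ranges of $u$. The range $u\le2\ell$ contributes $O(\ell)$, and $w\ell\ll\ell^{-4}$. The range $u\ge n/20$ contributes $O(w^{-1}e^{-c\ell^2})$.

On $[2\ell,n/20]$ we may replace $\partial^da_\sigma$ by $e^{-u/2}\phi$ with $\phi=(-wu)^de^{-\sigma u}$, by \eqref{aa}. Here $|\phi|\ll e^{-wu/2}$ and $|\phi'|\ll we^{-wu/2}$. On $[u_{i-1},u_i]$ the projection $P$ gives the best approximation by a multiple of $h_i$. Its squared error is therefore at most
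\[
\int_{u_{i-1}}^{u_i}\big(\phi-\phi(u_i)\psi_i\big)^2du\ll\Delta_i\big(\delta+(\delta wu_i)^2\big)e^{-wu_{i-1}}\ll\delta\,\Delta_i\,e^{-wu_i/2}.
\]
The sum over $i$ is $O(\delta/w)$. Since $\delta\sim\ell^{-4}$, this proves d).\eop

\begin{thebibliography}{DPSZ}

\bibitem[AT]{AT} R.~J.~Adler, J.~E.~Taylor: \emph{Random Fields and Geometry.} Springer, 2007.

\bibitem[AD]{AD} F.~Aurzada, S.~Dereich: \emph{Universality of the asymptotics of the one-sided exit problem for integrated processes.} Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 49} (2013), 236--251.

\bibitem[Be]{Be} W.~Beckner: \emph{Inequalities in Fourier analysis.} Ann. of Math. {\bf 102} (1975), 159--182.

\bibitem[DPSZ]{DPSZ} A.~Dembo, B.~Poonen, Q.-M.~Shao, O.~Zeitouni: \emph{Random polynomials having few or no real zeros.} J. Amer. Math. Soc. {\bf 15} (2002), 857--892.

\bibitem[FTZ]{FTZ} W.~FitzGerald, R.~Tribe, O.~Zaboronski: \emph{Asymptotic expansions for a class of Fredholm Pfaffians and interacting particle systems.} Ann. Probab. {\bf 50} (2022); arXiv:2107.14504.

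\bibitem[Ha]{Ha} T.~E.~Harris: \emph{A lower bound for the critical probability in a certain percolation process.} Proc. Cambridge Philos. Soc. {\bf 56} (1960), 13--20.

\bibitem[Ki]{Ki} S.~Kim: \emph{Random lattice vectors in a set of size $O(n)$.} Int. Math. Res. Not. (2020), no.~5, 1385--1416.

\bibitem[Kl]{Kl} B.~Klartag: \emph{Poisson approximation of random lattices.} arXiv:2605.10479.

\bibitem[Me]{Me} E.~Meckes: \emph{On the approximate normality of eigenfunctions of the Laplacian.} Trans. Amer. Math. Soc. {\bf 361} (2009), 5377--5399.

\bibitem[NP]{NP} I.~Nourdin, G.~Peccati: \emph{Normal Approximations with Malliavin Calculus.} Cambridge University Press, 2012.

\bibitem[PS]{PS} M.~Poplavskyi, G.~Schehr: \emph{Exact persistence exponent for the $2d$-diffusion equation and related Kac polynomials.} Phys. Rev. Lett. {\bf 121} (2018), 150601.

\bibitem[Ro]{Ro} C.~A.~Rogers: \emph{Mean values over the space of lattices.} Acta Math. {\bf 94} (1955), 249--287.

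\bibitem[SaS]{SaS} P.~Sarnak, A.~Str\"ombergsson: \emph{Minima of Epstein's zeta function and heights of flat tori.} Invent. Math. {\bf 165} (2006), 115--151.

\bibitem[So]{So} A.~S\"odergren: \emph{On the value distribution of the Epstein zeta function in the critical strip.} Duke Math. J. {\bf 162} (2013), 1--48.

\bibitem[SS1]{SS1} A.~Str\"ombergsson, A.~S\"odergren: \emph{On the generalized circle problem for a random lattice in large dimension.} Adv. Math. {\bf 345} (2019), 1042--1074.

\bibitem[SS2]{SS2} A.~Str\"ombergsson, A.~S\"odergren: \emph{On a mean value formula for multiple sums over a lattice and its dual.} arXiv:2211.05454.

\end{thebibliography}

\end{document}
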